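\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Polynomial bounds for mass-critical NLS]{Polynomial spacetime bounds for mass-critical NLS with spherical symmetry and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

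\begin{abstract}
We consider the defocusing mass-critical NLS $iu_t+\Delta u=|u|^{\frac4d}u$ in dimensions $d\ge2$. We prove that every radial $L^2_x$ solution of mass $M\ge1$ satisfies
$$\int_\R\int_{\R^d}|u|^{\frac{2(d+2)}d}\,dx\,dt\le C_d\,M^{1+\frac2{d-1}}.$$
The exponent cannot be lowered below $1+\frac1d$. Earlier proofs of scattering argue by contradiction and give no explicit bound. Ours is direct: it uses a virial functional that is bounded on $L^2_x$, and needs neither concentration compactness nor almost periodic solutions. Polynomial bounds also hold under splitting spherical symmetry. As an application, we prove the radial scattering conjecture for a range of fractional mass-critical equations, both in the defocusing case and in the focusing case below the ground state mass.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $d\ge2$. We study the defocusing mass-critical Schr\"odinger equation
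\begin{align}\label{nls}
iu_t+\Delta u=|u|^{q}u=:F(u),\qquad q=\tfrac4d .
\end{align}
The scaling $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$ preserves the equation and the two quantities
\begin{align*}
M(u)=\int_{\R^d}|u(t,x)|^2dx,\qquad S_I(u)=\int_I\int_{\R^d}|u(t,x)|^{q+2}dx\,dt,
\end{align*}
with the time interval $I$ rescaled accordingly. The mass $M(u)$ is conserved. The scattering size $S_I(u)$ measures the total effect of the nonlinearity during $I$.

\begin{defn}[Solution]
A solution on an interval $I$ is a function $u\in C(I;L^2_x)$ which has $S_J(u)<\infty$ for every compact $J\subset I$ and satisfies the Duhamel formula for \eqref{nls}. A global solution \emph{scatters} if $e^{-it\Delta}u(t)$ converges in $L^2_x$ as $t\to\infty$ and as $t\to-\infty$.
\end{defn}

The local and small data theory is due to Cazenave and Weissler \cite{CW}. For large data, the scattering conjecture asserts that all solutions are global and obey
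\begin{align}\label{conj}
S_\R(u)\le C(M(u)).
\end{align}
For radial data this was proved by Tao, Visan and Zhang \cite{TVZ} when $d\ge3$ and by Killip, Tao and Visan \cite{KTV} when $d=2$; see also \cite{KVZ}. Li and Zhang \cite{LZ} simplified the argument for $d\ge4$. They showed that every radial solution which is almost periodic modulo scaling lies in $H^{1+\eps}_x$ and has localized kinetic energy, so that a truncated virial identity applies to it. Dodson \cite{D1,D2} then removed the symmetry assumption.

Each of these proofs assumes that \eqref{conj} fails, extracts an almost periodic solution of minimal mass, and excludes it. They give no information on the size of $C(M)$. Its behavior for small $M$ is described in \cite{DMR}, but we know of no explicit upper bound for large $M$. For the energy-critical equation, the bounds obtained by induction on energy or by Morawetz estimates are at least exponential in the energy, even for radial data \cite{Bo,Tao,CKSTT}.

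We show that the growth in \eqref{conj} is polynomial for radial data, and more generally under a symmetry of the kind considered in \cite{LZ2}.

\begin{defn}[Splitting spherical symmetry]
Fix a splitting $\R^d=\R^{d_1}\times\dots\times\R^{d_m}$ with all $d_j\ge2$, write $x=(x^{(1)},\dots,x^{(m)})$, and put $k=\min_jd_j-1$. A function is \emph{$k$-symmetric} if it depends only on $|x^{(1)}|,\dots,|x^{(m)}|$. Radial functions correspond to $m=1$ and $k=d-1$.
\end{defn}

\begin{thm}[Polynomial bounds]\label{main}
Let $d\ge2$, and let $u_0\in L^2_x(\R^d)$ be $k$-symmetric with mass $M\ge1$. Then the solution of \eqref{nls} with initial data $u_0$ is global, scatters, and satisfies
\begin{align}\label{poly}
S_\R(u)\le C_d\,M^{1+\frac2k}.
\end{align}
The supremum over radial solutions of mass $M\ge1$ obeys
\begin{align}\label{twosided}
c_d\,M^{1+\frac1d}\le\sup S_\R(u)\le C_d\,M^{1+\frac2{d-1}} .
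\end{align}
\end{thm}

For example, radial solutions of the planar cubic equation satisfy $\iint|u|^4\le CM^3$. Theorem \ref{main} follows from an a priori estimate that also controls the kinetic energy. Let $A=\frac1{2i}(x\cdot\nabla+\nabla\cdot x)$ be the generator of dilations.

\begin{thm}[Integrated kinetic energy]\label{virial}
Let $d\ge2$ and $\theta=\frac12+\frac k{4d}$. There is a constant $C_0=C_0(d)$ with the following property. Let $u\in C(I;H^1_x)$ be a $k$-symmetric solution of mass $M$ on a compact interval $I$, and let $R\ge C_0(1+M^{2/k})$. Then
\begin{align}\label{apriori}
\int_I\bigl\|(1+A^2/R^2)^{-\theta/2}\nabla u(t)\bigr\|_{L^2_x}^2dt+S_I(u)\le C_0RM .
\end{align}
\end{thm}

We add some comments.

\begin{rem}
In \cite{LZ}, additional regularity is first proved for almost periodic solutions and is then inserted into the virial identity. Estimate \eqref{apriori} performs both steps at once, for every symmetric solution. Its right side involves only the mass. The proof does not use any of the large data results quoted above.
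\end{rem}

\begin{rem}
Two questions remain open. We do not determine the optimal exponent in \eqref{twosided}. We also obtain no large data bound without symmetry. Our errors are controlled by $M^{2/d}R^{-k/d}$, and for $k=0$ this quantity cannot be made small by increasing $R$.
\end{rem}

\subsection{An application to fractional equations}
The virial identity behind Theorem \ref{virial} uses only gauge invariance and the homogeneity of the energy. It therefore also applies to
\begin{align}\label{fnls}
iu_t=(-\Delta)^\beta u+\mu|u|^{q}u,\qquad q=\tfrac{4\beta}d,\quad\mu=\pm1 .
\end{align}
Solutions, $S_I$ and scattering are defined as before, with this value of $q$ and the propagator $e^{-it(-\Delta)^\beta}$. Let $M_\beta$ be the largest number such that
\begin{align}\label{gn}
\frac2{q+2}\|f\|_{q+2}^{q+2}\le\Bigl(\frac{M(f)}{M_\beta}\Bigr)^{q/2}\bigl\||\nabla|^\beta f\bigr\|_2^2\qquad\text{for all }f\in H^\beta_x .
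\end{align}
This is the mass of the ground state \cite{FLS}. The corresponding standing wave does not scatter, so the threshold in the next theorem is sharp.

\begin{thm}[Scattering for fractional NLS]\label{frac}
Let $d\ge3$ and $\frac d{2(d-1)}<\beta<1$. Let $u_0\in L^2_x(\R^d)$ be radial with mass $M$. If $\mu=-1$, assume that $M<M_\beta$. Then the solution of \eqref{fnls} with initial data $u_0$ is global and scatters. If $\mu=1$ and $M\ge1$, then
$$S_\R(u)\le C_{d,\beta}\,M^{1+\frac{2\beta}{2\beta(d-1)-d}}.$$
\end{thm}

Radial Strichartz estimates for \eqref{fnls} are in \cite{GW}, and the radial energy-critical problem is studied in \cite{GSWZ}. We are not aware of an earlier large data scattering theorem in $L^2_x$ for \eqref{fnls}.

\subsection{Main idea of the proof: a bounded virial functional}
The virial identity says that $\langle Au,u\rangle$ increases at a rate proportional to the energy. Neither quantity is controlled by the mass. Truncation in space or in frequency introduces a length scale, which must then be compared with the unknown scale of the solution. We truncate in $A$ instead, and use $\langle f(A)u,u\rangle$, where $f$ is close to $\xi$ for $|\xi|\ll R$ and is bounded by $CR$. This functional is scale invariant and is at most $CRM$.

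We write $f(A)$ as a superposition of dilations by factors $e^y$, mostly with $|y|\lsm1/R$. The nonlinearity then contributes the potential energy, up to an error that is \emph{quadratic} in the difference between $u$ and its dilate. This difference comes mainly from waves that are far from the origin compared with their wavelength. By symmetry such waves live in fewer effective dimensions, where the nonlinearity is subcritical. The error is therefore absorbed by the main terms once $R$ exceeds a power of the mass.

Functions of $A$ have long served as propagation observables in linear scattering \cite{Pe}. Soffer \cite{So} uses $\tanh(A/R)$ to obtain monotone quantities. Liu and Soffer \cite{LS} and Soffer and Wu \cite{SW} apply such observables to nonlinear solutions that are assumed bounded in $H^1_x$. What is new here is the treatment of the critical nonlinearity by the mass alone. Summing Strichartz estimates over short time intervals, as in Lemma \ref{L:str}, is a device from \cite{ST,BGT}.

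\section{Preliminaries}

\subsection{Some notation}
We write $X\lsm X'$ if $X\le CX'$ with $C$ depending only on $d$ (and on $\beta$ in Section \ref{S:frac}). The inner product is $\langle f,g\rangle=\int f\bar g$. Until Section \ref{S:frac} we use
\begin{align*}
\nu=\frac{d-2}2,\qquad\sigma=\frac2{q+2},\qquad\gamma=\frac kd,\qquad p=\frac{2d}{d-2}\quad(p=\infty\text{ if }d=2).
\end{align*}
Thus $\frac1{p'}=\frac1p+\frac2d=\frac12+\frac1d$ and $\theta=\frac12+\frac\gamma4$. We need three normalizations of the dilation:
\begin{align*}
U_yf(x)=e^{dy/2}f(e^yx),\qquad T_y=e^{-\sigma y}U_y,\qquad V_y=e^{-y}U_y .
\end{align*}
Here $U_y=e^{iyA}$ is unitary on $L^2_x$, the operator $T_y$ is an isometry of $L^{q+2}_x$, and $\nabla V_y=U_y\nabla$.

For $\frac12<\theta<1$ define the Bessel kernel
\begin{align*}
b(y)=\frac1{\Gamma(\theta)}\int_0^\infty\lambda^{\theta-1}e^{-\lambda}\frac{e^{-y^2/4\lambda}}{\sqrt{4\pi\lambda}}\,d\lambda,\qquad b_R(y)=Rb(Ry).
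\end{align*}
It is even, positive, and decreasing in $|y|$. Moreover
\begin{align}\label{bessel}
b(y)\lsm e^{-|y|/2},\qquad\int_\R b_R(y)e^{iy\xi}dy=(1+\xi^2/R^2)^{-\theta}.
\end{align}

\subsection{Local theory}
We use the following standard facts; see \cite{CW,Caz}.

\begin{lem}\label{L:local}
Every $u_0\in L^2_x$ generates a unique solution $u$ of \eqref{nls} on a maximal interval $I$. It conserves mass and inherits the rotational symmetries of $u_0$. In addition:
\begin{enumerate}
\item If $S_I(u)<\infty$, then $I=\R$ and $u$ scatters.
\item If $u_0\in H^1_x$, then $u\in C(I;H^1_x)$.
\item If $u_{0,n}\to u_0$ in $L^2_x$ and $J\subset I$ is compact, then the solutions $u_n$ exist on $J$ for large $n$, and $S_J(u_n)\to S_J(u)$.
\end{enumerate}
\end{lem}

\subsection{Cylindrical coordinates}
Write $x=e^s\omega$, with $(s,\omega)$ in the cylinder $\cC=\R\times S^{d-1}$, and set
\begin{align*}
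w=e^{\nu s}u,\qquad W=|x|^2|u|^q=|e^sw|^q .
\end{align*}
Let $\cZ$ consist of the vector fields $\partial_s$ and $x_a\partial_b-x_b\partial_a$, $a<b$. Put
$$D=-i\partial_s,\qquad\Lambda^2=-\Delta_\cC=-\sum_{Z\in\cZ}Z^2,\qquad\cD=(\Lambda^2+\nu^2)^{1/2}.$$
Every $Z\in\cZ$ commutes with $D$ and $\Lambda$, and $\|Zf\|_2\le\|\Lambda f\|_2$. Equation \eqref{nls} becomes
\begin{align}\label{cyl}
ie^{2s}w_t=\cD^2w+Ww .
\end{align}
Norms of $w$ and $W$ are taken on $\cC$. With $\Pi(t)=\|u(t)\|_{q+2}^{q+2}$, we have
\begin{align}\label{dict}
\|e^sw\|_2^2=M,\qquad\|W\|_{d/2}=M^{2/d},\qquad\int_\cC W|w|^2=\Pi,\qquad\|\cD w\|_2=\|\nabla u\|_2 .
\end{align}
The dilation $V_y$ corresponds to the translation $\tau_yw=w(s+y,\omega)$. In particular,
\begin{align}\label{dict2}
\|V_yu-u\|_{p}=\|\tau_yw-w\|_p,\qquad\langle U_y\nabla u,\nabla u\rangle=\langle\tau_y\cD w,\cD w\rangle .
\end{align}
When $d=2$, the function $w$ depends only on $s$ and need not be in $L^2(\cC)$. In that case $\cD w=|D|w$ is defined through $\partial_sw\in L^2$. Every multiplier whose action on $w$ we estimate in $L^2(\cC)$ contains a factor $\partial_s$ or $\cD$, so this causes no difficulty.

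For $N\ge1$ let $P_N=e^{-\Lambda^2/N^2}$. This is the tensor product of the heat operators of $\R$ and $S^{d-1}$ at time $N^{-2}\le1$. The Gaussian bounds for these kernels and their first derivatives, together with Schur's test, give
\begin{align}\label{heat}
\|e^{cs}P_Nf\|_r+N^{-1}\|e^{cs}ZP_Nf\|_r\lsm\|e^{cs}f\|_r
\end{align}
for $1\le r\le\infty$, $0\le c\le2$ and $Z\in\cZ$. The operator $P_N$ preserves $k$-symmetry.

\subsection{Strichartz estimates}
Recall that in $\R^n$ a pair $(a,r)$ with $2<a\le\infty$ and $\frac2a+\frac nr=\frac n2$ is admissible. For such a pair, if $(i\partial_t+\Delta)\phi=f_1+f_2$ on an interval containing $t_*$, then \cite{KT}
\begin{align}\label{stri}
\|\phi\|_{L^a_tL^r_x}\lsm\|\phi(t_*)\|_2+\|f_1\|_{L^1_tL^2_x}+\|f_2\|_{L^{a'}_tL^{r'}_x}.
\end{align}

Fix $Z\in\cZ$. If $f$ is $k$-symmetric, then for each $j$ the function $Zf$ is the product of $h_j(x^{(j)}/|x^{(j)}|)$ and a function that is radial in $x^{(j)}$. Here $h_j$ is either $1$ or a coordinate function, and it depends only on $Z$ and $j$. We say that a function which factors in this way for every $j$ has \emph{type $Z$}. The next lemma is the only place where the symmetry is used.

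\begin{lem}[Strichartz estimate on the cylinder]\label{L:str}
Let $I=[t_0,t_1]$. Suppose that $z\in C(I;L^2_{\rm loc})$, $G_1$ and $G_2$ have type $Z$ and satisfy
$$ie^{2s}z_t-\cD^2z=G_1+G_2\quad\text{on }I\times\cC .$$
Then for every $N\ge1$,
\begin{align*}
\|z\|_{L^2_tL^p}\lsm{}&N^{-\frac\gamma2}\|e^sz(t_0)\|_2+N^{-\frac{1+\gamma}2}\bigl(N\|z\|_{L^2_tL^2}+\|\nabla z\|_{L^2_tL^2}+\|G_1\|_{L^2_tL^2}\bigr)\\
&+N^{-\gamma}\|G_2\|_{L^2_tL^{p'}} .
\end{align*}
\end{lem}

\begin{proof}
It suffices to prove the estimate with the left side restricted to $|s-\ell|\le1$ and the right side restricted to $|s-\ell|\le2$, uniformly in $\ell\in\mathbb Z$. Indeed, since $p'\le2\le p$, we may then square and sum in $\ell$. The equation and the estimate are invariant under $(t,s)\mapsto(e^{2\ell}t,s+\ell)$, so we may take $\ell=0$.

Return to $\R^d$, where $\tilde z=|x|^{-\nu}z$ solves $(i\partial_t+\Delta)\tilde z=|x|^{-\nu-2}(G_1+G_2)$. Choose smooth $k$-symmetric cutoffs $\chi_1,\dots,\chi_m$ supported in $e^{-2}<|x|<e^2$. We require that their sum equals $1$ for $e^{-1}\le|x|\le e$, and that $r=|x^{(j)}|\sim1$ on the support of $\chi_j$. Let $x'$ denote the variables other than $x^{(j)}$, and write
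$$\chi_j\tilde z=h_j\,r^{-(d_j-1)/2}\phi(t,r,x').$$
Extend $\phi$ by zero to $\R^n$, where $n=d-d_j+1\le d-k$. Separation of variables shows that $(i\partial_t+\Delta_{\R^n})\phi=f_1+f_2$. The term $f_1$ collects $G_1$, the commutator with $\chi_j$, and a constant multiple of $r^{-2}\phi$. At each time, with norms on the right taken over $|s|\le2$,
$$\|f_1\|_2\lsm\|z\|_2+\|\nabla z\|_2+\|G_1\|_2,\qquad\|f_2\|_{p'}\lsm\|G_2\|_{p'} .$$

The pair $(\frac{2d}n,p)$ is admissible in $\R^n$, and $\frac12-\frac n{2d}\ge\frac\gamma2$. Let $J\subset I$ have length at most $1/N$, and let $t_*\in J$. By \eqref{stri} and H\"older's inequality in time,
\begin{align*}
\|\phi\|_{L^2(J;L^p)}\lsm N^{-\frac\gamma2}\Bigl(\|\phi(t_*)\|_2+N^{-\frac12}\|f_1\|_{L^2(J;L^2)}+N^{-\frac\gamma2}\|f_2\|_{L^2(J;L^{p'})}\Bigr).
\end{align*}
If $|I|\le1/N$, take $J=I$ and $t_*=t_0$. Otherwise divide $I$ into intervals $J$ with $\frac1{2N}\le|J|\le\frac1N$. In each of them choose $t_*$ with $\|\phi(t_*)\|_2^2\le2N\|\phi\|_{L^2(J;L^2)}^2$. Squaring and summing over $J$ and $j$ proves the lemma.
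\end{proof}

\section{Theorem \ref{virial} implies Theorem \ref{main}}\label{S:apply}

We take Theorem \ref{virial} for granted in this section.

\begin{proof}[Proof of Theorem \ref{main}]
Approximate $u_0$ in $L^2_x$ by $k$-symmetric $H^1_x$ functions of the same mass $M\ge1$. Let $J$ be a compact subinterval of the lifespan of $u$. By Lemma \ref{L:local}, we may apply Theorem \ref{virial} to the approximating solutions on $J$, with $R=2C_0M^{2/k}$, and pass to the limit. This gives
$$S_J(u)\le2C_0^2M^{1+\frac2k}.$$
Since $J$ is arbitrary, Lemma \ref{L:local} shows that $u$ is global and scatters, and \eqref{poly} follows. Taking $k=d-1$ gives the upper bound in \eqref{twosided}.

For the lower bound, let $u_0=M^{1/2}\pi^{-d/4}e^{-|x|^2/2}$. Its energy satisfies
$$E=\tfrac12\|\nabla u_0\|_2^2+\tfrac1{q+2}\|u_0\|_{q+2}^{q+2}\lsm M^{1+\frac2d}.$$
Since $u_0$ is real, the classical virial identity \cite{Caz} gives $\|xu(t)\|_2^2=\|xu_0\|_2^2+8Et^2$. Hence $\|xu(t)\|_2^2\lsm M$ for $|t|\le M^{-1/d}$. During this time, half of the mass stays in a ball whose radius depends only on $d$. H\"older's inequality yields $\Pi(t)\gtrsim M^{1+\frac2d}$, and integration in time gives $S_\R(u)\gtrsim M^{1+\frac1d}$.
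\end{proof}

\section{The proof of Theorem \ref{virial}}

The proof has two steps. We first establish a virial identity for a bounded functional; this step needs no symmetry. We then estimate its error by a bootstrap in a Besov norm.

Throughout this section, $u$ is as in Theorem \ref{virial}, $I=[t_0,t_1]$, and $R\ge8$. We abbreviate
\begin{align*}
S=S_I(u),\qquad\|\cdot\|_X=\|\cdot\|_{L^2_tL^p(I\times\cC)},\qquad\eps=M^{2/d}R^{-\gamma},
\end{align*}
and we let $\cK$ be the first term in \eqref{apriori}. Both $S$ and $\cK$ are finite. By \eqref{bessel} and \eqref{dict2},
\begin{align}\label{kin}
\cK=\int_I\int_\R b_R(y)\Re\langle U_y\nabla u,\nabla u\rangle\,dy\,dt=\bigl\|(1+D^2/R^2)^{-\theta/2}\cD w\bigr\|_{L^2_tL^2}^2 .
\end{align}

\subsection{A virial identity for finite dilations}

\begin{lem}\label{L:corr}
For every $y\in\R$,
\begin{align}\label{corr}
\frac d{dt}\Im\langle U_yu,u\rangle=2\sinh y\,\Re\langle U_y\nabla u,\nabla u\rangle+2\sinh(\sigma y)\,\Pi+O(e^{|y|}\cE_y),
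\end{align}
where $\cE_y=\int(|u|^q+|T_yu|^q)|T_yu-u|^2dx$. Furthermore,
\begin{align}\label{err}
\cE_y\lsm e^{|y|}\bigl(M^{2/d}\|\tau_yw-w\|_p^2+y^2\Pi\bigr).
\end{align}
\end{lem}

\begin{proof}
We have $u\in C(I;H^1_x)\cap C^1(I;H^{-1}_x)$ and $U_y^*=U_{-y}$. The equation therefore gives
$$\frac d{dt}\Im\langle U_yu,u\rangle=\Re\bigl\langle(U_y-U_{-y})u,\,-\Delta u+F(u)\bigr\rangle .$$
Since $\nabla U_y=e^yU_y\nabla$, the Laplacian contributes the first term in \eqref{corr}.

For $z_1,z_2\in\C$, Taylor's formula reads
$$|z_2|^{q+2}-|z_1|^{q+2}=(q+2)\Re\bigl((z_2-z_1)\overline{F(z_1)}\bigr)+O\bigl((|z_1|^q+|z_2|^q)|z_2-z_1|^2\bigr).$$
Take $z_1=u$ and $z_2=T_yu$, and integrate. The left side integrates to zero because $T_y$ is an isometry of $L^{q+2}_x$. Thus $\Re\langle T_yu,F(u)\rangle=\Pi+O(\cE_y)$. A change of variables shows that $\cE_{-y}=\cE_y$. Since $U_{\pm y}=e^{\pm\sigma y}T_{\pm y}$, we obtain \eqref{corr}.

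For \eqref{err}, write
$$T_yu-u=(V_yu-u)+(1-e^{-(1-\sigma)y})T_yu .$$
The second term contributes $O(y^2e^{|y|}\Pi)$, because $\frac12\le\sigma<1$. For the first term, use H\"older's inequality, \eqref{dict2}, and
$$\bigl\||u|^q\bigr\|_{d/2}+\bigl\||T_yu|^q\bigr\|_{d/2}=(1+e^{-q\sigma y})M^{2/d},\qquad q\sigma\le1.\qedhere$$
\end{proof}

\begin{prop}[Bounded virial identity]\label{P:virial}
We have
\begin{align}\label{bvirial}
|\cK+\sigma S|\lsm RM+R^{-1}S+M^{2/d}\int_\R\frac{b_R(y)}{|y|}e^{2|y|}\|\tau_yw-w\|_X^2\,dy .
\end{align}
\end{prop}

\begin{proof}
We may assume that the last integral is finite. Multiply \eqref{corr} by $b_R(y)/\sinh y$ and integrate over $|y|>\eta$ and $t\in I$. The left side becomes the increment of $\langle f_\eta(A)u,u\rangle$ over $I$, where
$$f_\eta(\xi)=2\int_\eta^\infty\frac{y\,b_R(y)}{\sinh y}\cdot\frac{\sin y\xi}y\,dy .$$
The first factor in the integrand is positive, decreasing, and at most $Rb(0)$. The integrals of the second factor over subintervals of $(0,\infty)$ are uniformly bounded. By the second mean value theorem, $|f_\eta|\lsm R$ uniformly in $\eta$ and $\xi$. The left side is therefore $O(RM)$.

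Now let $\eta\to0$. The first term on the right of \eqref{corr} gives $2\cK$, by \eqref{kin}. The second gives
$$2S\int_\R b_R(y)\frac{\sinh\sigma y}{\sinh y}\,dy=2\bigl(\sigma+O(R^{-2})\bigr)S .$$
For the third, use \eqref{err}, $|\sinh y|\ge|y|$, and $\int b_R(y)|y|e^{2|y|}dy\lsm R^{-1}$.
\end{proof}

\subsection{Control of the error}
Put $\alpha=\gamma/4$ and define
\begin{align*}
Y=\sup_{N\ge R}\ \max_{Z\in\cZ}\ (N/R)^\alpha\bigl\|N^{-1}ZP_Nw\bigr\|_X .
\end{align*}
This quantity controls the differences in \eqref{bvirial}.

\begin{lem}\label{L:besov}
For $N\ge R$ and $y\in\R$,
\begin{align}
\|w-P_Nw\|_X&\lsm(R/N)^\alpha\,Y,\label{besov1}\\
\|\tau_yw-w\|_X&\lsm\bigl(|Ry|^\alpha+|Ry|\bigr)Y.\label{besov2}
\end{align}
\end{lem}

\begin{proof}
Substituting $\lambda=2/K^2$ in $w-P_Nw=\int_0^{N^{-2}}\Lambda^2e^{-\lambda\Lambda^2}w\,d\lambda$, we get
$$w-P_Nw=-4\sum_{Z\in\cZ}\int_{\sqrt2N}^\infty(K^{-1}ZP_K)(K^{-1}ZP_K)w\,\frac{dK}K .$$
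By \eqref{heat}, the integrand has $X$ norm $O((R/K)^\alpha Y)$. This proves \eqref{besov1}. Next,
$$\|\tau_yw-w\|_X\le2\|w-P_Nw\|_X+|y|\,\|\partial_sP_Nw\|_X\lsm(1+N|y|)(R/N)^\alpha Y .$$
Choosing $N=\max(R,|y|^{-1})$ gives \eqref{besov2}.
\end{proof}

\begin{prop}\label{P:boot}
There is $\eps_0=\eps_0(d)>0$ such that, if $\eps\le\eps_0$, then
\begin{align}\label{boot}
RM^{2/d}Y^2\lsm\eps\,(RM+\cK+S).
\end{align}
\end{prop}

\begin{proof}
Fix $N\ge R$ and $Z\in\cZ$. Set
$$B=N^{-1}ZP_N,\qquad\tilde B=e^{2s}Be^{-2s},\qquad z=Bw .$$
By \eqref{cyl}, we have $ie^{2s}z_t-\cD^2z=G_1+G_2$, where
$$G_1=(\tilde B-B)\cD^2w,\qquad G_2=\tilde B(Ww).$$
Conjugation by $e^{2s}$ replaces $\partial_s$ by $\partial_s-2$. Therefore
\begin{align}\label{tildeB}
\tilde B=N^{-1}\tilde Z\,e^{(4-4iD)/N^2}P_N,
\end{align}
where $\tilde Z=Z-2$ if $Z=\partial_s$, and $\tilde Z=Z$ otherwise. In particular, $z$, $G_1$ and $G_2$ have type $Z$. We estimate the terms in Lemma \ref{L:str} in turn.

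\smallskip
\emph{The linear terms.} By \eqref{heat} and \eqref{dict}, $\|e^sz(t_0)\|_2\lsm M^{1/2}$. Since
$$|e^{(4-4i\xi)/N^2}-1|\lsm\frac{1+|\xi|}{N^2},$$
formula \eqref{tildeB} and the spectral theorem give, at each time,
$$\|G_1\|_2\lsm N^{-1}\bigl\|(1+\Lambda^2/N^2)P_N\cD^2w\bigr\|_2\lsm\|P_{2N}\cD w\|_2 .$$
In the same way, $N\|z\|_2+\|\nabla z\|_2\lsm\|P_{2N}\cD w\|_2$. Because $N\ge R$,
$$P_{2N}^2\le e^{-D^2/2N^2}\lsm(N/R)^{2\theta}(1+D^2/R^2)^{-\theta}.$$
Hence, by \eqref{kin},
\begin{align}\label{lin}
N\|z\|_{L^2_tL^2}+\|\nabla z\|_{L^2_tL^2}+\|G_1\|_{L^2_tL^2}\lsm(N/R)^\theta\cK^{1/2}.
\end{align}

\smallskip
\emph{The nonlinear term.} By \eqref{heat} with $c=2$, the operators $\tilde B$ and $e^{2s}P_Ne^{-2s}$ are bounded on $L^{p'}$. H\"older's inequality and \eqref{dict} give
$$\|Ww\|_{p'}\le\|W^{1/2}\|_d\,\|W^{1/2}w\|_2=M^{1/d}\Pi^{1/2}.$$
This yields the crude bound
\begin{align}\label{crude}
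\|G_2\|_{L^2_tL^{p'}}\lsm M^{1/d}S^{1/2}.
\end{align}

To improve it, let $w_N=P_Nw$ and $W_N=|e^sw_N|^q$. Apply \eqref{heat} with $(c,r)=(1,2)$ and with $(c,r)=(\frac q{q+2},q+2)$. This gives
$$\|W_N\|_{d/2}\lsm M^{2/d},\qquad\int_\cC W_N|w_N|^2\lsm\Pi .$$
Pointwise, we have
\begin{align*}
|Ww-W_Nw_N|&\lsm(W+W_N)|w-w_N|,\\
|\tilde Z(W_Nw_N)|&\lsm W_N(|Zw_N|+|w_N|).
\end{align*}
Split
$$G_2=\tilde B(Ww-W_Nw_N)+N^{-1}(e^{2s}P_Ne^{-2s})\tilde Z(W_Nw_N).$$
By H\"older's inequality,
$$\|G_2\|_{p'}\lsm M^{2/d}\bigl(\|w-w_N\|_p+N^{-1}\|Zw_N\|_p\bigr)+N^{-1}M^{1/d}\Pi^{1/2}.$$
Taking the $L^2_t$ norm and using \eqref{besov1}, we arrive at
\begin{align}\label{fine}
\|G_2\|_{L^2_tL^{p'}}\lsm M^{2/d}(R/N)^\alpha Y+N^{-1}M^{1/d}S^{1/2}.
\end{align}

\smallskip
\emph{The bootstrap.} Note that $\alpha+\theta=\frac{1+\gamma}2$ and $\alpha\le\frac\gamma2$. Lemma \ref{L:str} and \eqref{lin} give
\begin{align*}
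(N/R)^\alpha\|z\|_X\lsm R^{-\frac\gamma2}M^{\frac12}+R^{-\frac{1+\gamma}2}\cK^{\frac12}+N^{-\gamma}(N/R)^\alpha\|G_2\|_{L^2_tL^{p'}} .
\end{align*}
Inserting \eqref{crude} shows that $Y<\infty$. Inserting \eqref{fine} instead, and taking the supremum over $N$ and $Z$, we find
$$Y\lsm R^{-\frac\gamma2}M^{\frac12}+R^{-\frac{1+\gamma}2}\cK^{\frac12}+\eps Y+R^{-1-\gamma}M^{\frac1d}S^{\frac12}.$$
If $\eps_0$ is small, the term $\eps Y$ can be absorbed on the left. Squaring and multiplying by $RM^{2/d}$ gives
$$RM^{2/d}Y^2\lsm\eps RM+\eps\cK+\eps^2R^{-1}S,$$
which implies \eqref{boot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{virial}]
By \eqref{besov2}, \eqref{bessel} and $R\ge8$, the last term in \eqref{bvirial} is at most a constant times
$$RM^{2/d}Y^2\int_\R e^{-|y|/4}\bigl(|y|^{2\alpha}+y^2\bigr)\frac{dy}{|y|}\lsm RM^{2/d}Y^2 .$$
Propositions \ref{P:virial} and \ref{P:boot} therefore show that, when $\eps\le\eps_0$,
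$$\cK+\sigma S\lsm RM+(\eps+R^{-1})(\cK+S).$$
If $R\ge C_0(1+M^{2/k})$, then $\eps=(M^{2/k}/R)^\gamma\le C_0^{-\gamma}$ and $R^{-1}\le C_0^{-1}$. For $C_0$ large, the last term is absorbed on the left, and \eqref{apriori} follows.
\end{proof}

\section{The proof of Theorem \ref{frac}}\label{S:frac}

We follow the same scheme. In this range of $\beta$, Sobolev embedding on the line can replace Lemma \ref{L:str}. Now let
\begin{align*}
q=\frac{4\beta}d,\qquad\sigma=\frac{2\beta}{q+2},\qquad\delta=2\beta-1-\frac q2,\qquad\theta=\frac12+\frac\delta4,\qquad\eps=M^{q/2}R^{-\delta}.
\end{align*}
The hypothesis on $\beta$ gives $0<\delta<1$. As before, $T_y=e^{-\sigma y}U_y$ is an isometry of $L^{q+2}_x$, and $\Pi=\|u\|_{q+2}^{q+2}$.

\subsection{Reduction to an a priori bound}
For $\frac d{2d-1}<\beta<1$, radial functions satisfy the Strichartz estimate \cite{GW}
$$\|u\|_{L^\infty_tL^2_x\cap L^{q+2}_{t,x}}\lsm\|u(0)\|_2+\bigl\|(i\partial_t-(-\Delta)^\beta)u\bigr\|_{L^{(q+2)/(q+1)}_{t,x}} .$$
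The usual contraction argument and the fractional chain rule \cite{ChW} then give Lemma \ref{L:local} for radial solutions of \eqref{fnls}, with $H^\beta_x$ in place of $H^1_x$. As in Section \ref{S:apply}, it suffices to bound $S=S_I(u)$ in terms of $M$ for radial solutions $u\in C(I;H^\beta_x)$ on a compact interval $I$.

Set $w(s)=e^{(d/2-\beta)s}u(e^s)$, a function on $\R$, and let $\hat w$ be its unitary Fourier transform. The Mellin transform diagonalizes the kinetic energy (see \cite{Ya}):
\begin{align*}
\bigl\||\nabla|^\beta u\bigr\|_2^2=\int_\R a(\xi)|\hat w(\xi)|^2d\xi,\qquad a(\xi)=4^\beta|S^{d-1}|\,\biggl|\frac{\Gamma(\frac{d+2\beta}4+\frac{i\xi}2)}{\Gamma(\frac{d-2\beta}4+\frac{i\xi}2)}\biggr|^2 .
\end{align*}
By Stirling's formula, $a(\xi)\sim(1+|\xi|)^{2\beta}$. Define
$$\cK=\int_I\int_\R(1+\xi^2/R^2)^{-\theta}a(\xi)|\hat w(t,\xi)|^2d\xi\,dt .$$
The dilation $e^{-\beta y}U_y$ corresponds to $\tau_y$. By polarization and \eqref{bessel},
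$$\cK=\int_I\int_\R b_R(y)\Re\bigl\langle U_y|\nabla|^\beta u,|\nabla|^\beta u\bigr\rangle\,dy\,dt .$$

\subsection{The virial estimate}
Since $|\nabla|^\beta U_y=e^{\beta y}U_y|\nabla|^\beta$, the proof of \eqref{corr} gives
\begin{align}\label{fcorr}
\frac d{dt}\Im\langle U_yu,u\rangle=2\sinh(\beta y)\Re\bigl\langle U_y|\nabla|^\beta u,|\nabla|^\beta u\bigr\rangle+2\mu\sinh(\sigma y)\Pi+O(e^{|y|}\cE_y).
\end{align}

Let $f,g$ be radial, and let $w_g(s)=e^{(d/2-\beta)s}g(e^s)$. H\"older's inequality in the variable $s$ and the embedding $\dot H^{q/4}(\R)\subset L^{4/(2-q)}(\R)$ give
\begin{align}\label{sob}
\int_{\R^d}|f|^q|g|^2dx\lsm\|f\|_2^q\,\bigl\||D|^{q/4}w_g\bigr\|_{L^2(\R)}^2 .
\end{align}
Splitting $T_yu-u$ as in the proof of \eqref{err}, with $e^{-\beta y}U_y$ in place of $V_y$, we obtain
$$\cE_y\lsm e^{|y|}\Bigl(M^{q/2}\int_\R|\xi|^{q/2}\min(1,y^2\xi^2)|\hat w|^2d\xi+y^2\Pi\Bigr).$$
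For $R\ge8$, \eqref{bessel} implies
$$\int_\R\frac{b_R(y)}{|y|}e^{2|y|}\min(1,y^2\xi^2)\,dy\lsm R\log(1+\xi^2/R^2).$$
Moreover, $\log(1+\zeta^2)\lsm|\zeta|^{1+\delta}(1+\zeta^2)^{-\theta}$ for all real $\zeta$. Taking $\zeta=\xi/R$ yields
\begin{align}\label{key}
RM^{q/2}\int_I\int_\R|\xi|^{q/2}\log(1+\xi^2/R^2)|\hat w|^2d\xi\,dt\lsm\eps\cK .
\end{align}
Now multiply \eqref{fcorr} by $b_R(y)/\sinh(\beta y)$ and argue as in Proposition \ref{P:virial}. Since $\sigma/\beta=2/(q+2)$, we conclude that
\begin{align}\label{fvirial}
\Bigl|\cK+\frac{2\mu}{q+2}S\Bigr|\lsm RM+(\eps+R^{-1})(\cK+S).
\end{align}

\begin{proof}[Proof of Theorem \ref{frac}]
Suppose first that $\mu=1$. Take $R=C(1+M^{q/(2\delta)})$ with $C$ large. Then \eqref{fvirial} gives $S\lsm RM$. This is the stated bound, because $\frac q{2\delta}=\frac{2\beta}{2\beta(d-1)-d}$.

Suppose next that $\mu=-1$ and $M<M_\beta$. Let $\tilde u$ be the radial function corresponding to $\tilde w=e^{-D^2/R^2}w$, and put $\tilde S=S_I(\tilde u)$. Since $e^{-2\zeta^2}\le(1+\zeta^2)^{-\theta}$, and by Young's inequality,
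$$\int_I\bigl\||\nabla|^\beta\tilde u\bigr\|_2^2dt\le\cK,\qquad M(\tilde u(t))\le e^{2\beta^2/R^2}M .$$
Fix $\kappa$ with $(M/M_\beta)^{q/2}<\kappa<1$. By \eqref{gn}, we have $\frac2{q+2}\tilde S\le\kappa\cK$ for all large $R$.

Since $(1-e^{-\zeta^2})^2\lsm\log(1+\zeta^2)$, estimates \eqref{sob} and \eqref{key} give
$$\Theta:=\int_I\int_{\R^d}(|u|^q+|\tilde u|^q)|u-\tilde u|^2dx\,dt\lsm\eps R^{-1}\cK .$$
By Taylor's formula and Cauchy--Schwarz,
$$|S-\tilde S|\lsm S^{1/2}\Theta^{1/2}+\Theta\lsm R^{-1}S+\eps\cK .$$
Consequently
$$\frac2{q+2}S\le\kappa\cK+O\bigl((\eps+R^{-1})(\cK+S)\bigr).$$
Combining this with \eqref{fvirial}, we find
$$(1-\kappa)(\cK+S)\lsm RM+(\eps+R^{-1})(\cK+S).$$
Choose $R$ large, depending only on $M$, $d$ and $\beta$. The last term is then absorbed on the left, which bounds $S$ and completes the proof.
\end{proof}

\end{document}
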